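\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\ri}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rt}{\widetilde{r}}
\newcommand{\zt}{\widetilde{\zeta}}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\ad}{ad}

\title[Representation growth in arbitrary characteristic]{Representation growth of unitriangular and special linear groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the representation growth of the unitriangular groups over rings of integers of number fields. For every $n\geq4$, the number of twist classes of irreducible representations of $\U_n(\ri)$ of dimension at most $X$ is asymptotic to $cX^3(\log X)^{n-4}$. We also prove that the degree of representation growth of $\SL_n(\lri)$ is bounded by an absolute constant, for all $n\geq3$ and all compact discrete valuation rings $\lri$. This extends the theorem of Aizenbud and Avni for these groups to every positive characteristic. Both results follow from a method for counting characters of algebra groups over $\lri$ which needs no restriction on the prime.
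\end{abstract}
\maketitle

\section{Introduction and statement of main results}

For a group $G$, consider the numbers
\begin{align*}
r_m(G)&=|\{\text{irreducible complex characters of $G$ of degree $m$}\}|,\\
\rt_m(G)&=|\{\text{twist classes of such characters}\}|.
\end{align*}
Two characters lie in the same \emph{twist class} if one is the product of the other with a linear character. For profinite groups, all characters are assumed to be continuous.

\begin{dfn}
The \emph{representation} and \emph{twist representation zeta functions} of $G$ are
\[\zeta_G(s)=\sum_{m\geq1}r_m(G)m^{-s}\quad\text{and}\quad \zt_G(s)=\sum_{m\geq1}\rt_m(G)m^{-s},\]
whenever their coefficients are finite. We write $\alpha(G)$ for the abscissa of convergence of $\zeta_G(s)$.
\end{dfn}

Stasinski and Voll~\cite{StVo} computed $\zt_G(s)$ for three families of groups of class $2$ which generalise the Heisenberg group. Lins de Araujo~\cite{Lins} computed bivariate refinements for the same families. These formulae hold at every prime, and they show how the growth of representations changes with the dimension of the group.

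For families of unbounded class, and for simple groups of unbounded rank, there are two obstacles to such an understanding. Explicit formulae are out of reach: even the number of characters of $\U_n(\F_q)$ is difficult to compute~\cite{PaSo}. Moreover, the Kirillov orbit method is not available at small primes. In this paper we obtain growth rates in spite of both obstacles.

Throughout, $K$ is a number field with ring of integers $\ri$. We write $\lri$ for a compact discrete valuation ring \emph{of any characteristic}, $t$ for a uniformiser, and $q$ for the size of the residue field.

\subsection{Unitriangular groups}
Let $\U_n$ be the group scheme of upper unitriangular $n\times n$-matrices. Our first result determines the local coefficients up to a factor polynomial in $e$.

\begin{thm}\label{local}
Let $n\geq4$ and $D=\binom{\binom n2}{2}$. For every $\lri$, the irreducible character degrees of $\U_n(\lri)$ are powers of $q$, and for all $e\geq1$,
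\begin{equation}\label{bounds}
(1-q^{-2})\,q^{2e}\ \leq\ \rt_{q^e}(\U_n(\lri))\ \leq\ \binom{e+D-1}{e}q^{2e}.
\end{equation}
In particular, $\zt_{\U_n(\lri)}(s)$ has abscissa of convergence $2$. Furthermore,
\begin{equation}\label{first}
\rt_q(\U_n(\lri))=(n-2)(q-1)+(n-3)(q-1)^2.
\end{equation}
\end{thm}

\begin{thm}\label{global}
Let $n\geq4$, and let $\zeta_K$ be the Dedekind zeta function of $K$. Then
\[\zt_{\U_n(\ri)}(s)=\zeta_K(s-2)^{n-3}Z(s),\]
where $Z(s)$ is holomorphic for $\operatorname{Re}(s)>5/2$ and $Z(3)>0$. Consequently,
\[\sum_{m\leq X}\rt_m(\U_n(\ri))\sim\frac{Z(3)\,(\operatorname{Res}_{s=1}\zeta_K)^{n-3}}{3\,(n-4)!}\,X^3(\log X)^{n-4}.\]
\end{thm}

The Heisenberg group $\U_3(\mathbb Z)$ was treated by Nunley and Magid~\cite{NuMa}. Almost all local factors for $\U_4$ are covered by Rossmann's computations in dimension at most six~\cite{Ro}. Dung and Voll~\cite{DuVo} proved that, for any unipotent group scheme, the abscissa of convergence and the order of the leading pole do not depend on $K$. Theorem~\ref{global} determines these two invariants for every $\U_n$.

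There is a consequence for the bivariate zeta function considered in~\cite{Lins},
\[\mathcal Z^{\mathrm{irr}}_{\U_n(\ri)}(s_1,s_2)=\sum_{(0)\neq I\unlhd\ri}\zeta_{\U_n(\ri/I)}(s_1)\,|\ri:I|^{-s_2}.\]

\begin{cor}\label{biv}
Let $n\geq4$ and $\operatorname{Re}(s_1)>2$. The series $\mathcal Z^{\mathrm{irr}}_{\U_n(\ri)}(s_1,s_2)$ converges absolutely if and only if $\operatorname{Re}(s_2)>n$.
\end{cor}

These three statements are proved in Section~\ref{secU}.

\subsection{Special linear groups}
The groups $\SL_n(\lri)$, $n\geq3$, have polynomial representation growth~\cite{LuMa,Ja}, and Larsen and Lubotzky~\cite{LaLu} proved that $\alpha(\SL_n(\lri))\geq1/15$. For $\lri$ of characteristic zero, Aizenbud and Avni~\cite{AiAv} showed that $\alpha(\SL_n(\lri))$ is bounded independently of $n$, and Budur~\cite{Bu} lowered their bound to $2$. Their proofs rely on rational singularities of representation varieties.

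Comparisons between $\F_q[[t]]$ and rings of characteristic zero, as in~\cite{AKOV}, require the characteristic to be large in terms of $n$. They therefore say nothing about $\SL_n(\F_q[[t]])$ as $n\to\infty$ with $q$ fixed. Our second main result covers this case.

\begin{thm}\label{SL}
For every $n\geq3$ and every compact discrete valuation ring $\lri$,
\[\alpha(\SL_n(\lri))\leq 1+\frac{11n-8}{n(n-2)}<10.\]
If the characteristic of $\lri$ is zero or does not divide $n$, then
\[\alpha(\SL_n(\lri))\leq1+\frac8n.\]
\end{thm}

The proof is given in Section~\ref{secSL}. In contrast to Theorems~\ref{local} and~\ref{global}, the constants here are not sharp. We do not determine the limiting behaviour of $\alpha(\SL_n(\lri))$, and we do not treat other types of simple groups.

\subsection{The method}
Gutkin~\cite{Gu} and Halasi~\cite{Ha} showed that irreducible characters of finite algebra groups are induced from linear characters of algebra subgroups; see also Boyarchenko~\cite{Bo}. We carry out their induction over $\lri$, along a fixed flag of ideals, as in Vergne's construction of polarisations~\cite{Ve}. This attaches to each character a matching on the monomials $t^me_{ij}$, analogous to the rook placements in Andr\'e's work~\cite{An}.

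The two new ingredients are Propositions~\ref{mono} and~\ref{forced}. The first says that the matching is monotone under multiplication by $t$, so that only polynomially many cases arise. The second says that the matching forces the values of the inducing character on most monomials. Counting characters through their inducing subgroups goes back to~\cite{LuMa}. The use of a sparse graph in Section~\ref{secU} is in the spirit of the degenerations of~\cite{AiAv}.

\subsection{Notation}
The following notation is introduced in Section~\ref{secalg}.
\begin{center}
\begin{tabular}{c|l}
$J$ & the strictly upper triangular matrices over $\lri$, or $t\Mat_n(\lri)$\\
$\lp(a)$ & the leading position of $a\in J$\\
$\mu^-$ & the position preceding $\mu$\\
$W(a,b)$ & $(1+ab)(1+ba)^{-1}$\\
$(H_\mu,\lambda_\mu)$ & the state of a run at $\mu$\\
$I_\mu,\ L_\mu$ & $H_\mu\cap J_{>\mu}$, \ $H_\mu\cap J_{\geq\mu}$\\
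$\mu^*$ & the partner of $\mu$, or $0$ if there is none
\end{tabular}
\end{center}

\section{Characters of algebra groups and matchings}\label{secalg}

In this section, $J$ is either the $\lri$-algebra of strictly upper triangular $n\times n$-matrices or $t\Mat_n(\lri)$. Subalgebras are $\lri$-subalgebras without identity.

\subsection{Positions}
A \emph{position} is a matrix $t^me_{ij}$ lying in $J$, and $m$ is its \emph{level}. Fix real numbers $\tau>0$ and $w_1,\dots,w_n$, and set
\[v(t^me_{ij})=m\tau+w_j-w_i.\]
We assume that $v$ is positive on all positions. We also assume that distinct positions have distinct values, unless both are diagonal and have the same level.

Order the positions by $v$, breaking ties by $t^me_{ii}<t^me_{jj}$ for $i<j$. Multiplication by $t$ preserves this order, and $t\mu>\mu$. We adjoin a symbol $0$ as the predecessor of the least position.

The \emph{leading position} $\lp(a)$ of a nonzero $a\in J$ is the least of the positions $t^{\operatorname{ord}(a_{ij})}e_{ij}$. Put $\lp(0)=\infty$ and $v(a)=v(\lp(a))$, so that $v(ab)\geq v(a)+v(b)$. The sets
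\[J_{\geq\mu}=\{a\mid\lp(a)\geq\mu\},\qquad J_{>\mu}=\{a\mid\lp(a)>\mu\}\]
are open ideals. Their quotient has order $q$, and is annihilated by $t$ and, on both sides, by $J$. Conjugation by $1+J$ preserves leading positions.

\subsection{The commutator pairing}
The following is a version over $\lri$ of the key step in~\cite{Ha,Bo}. The elements $W(a,b)=(1+ab)(1+ba)^{-1}$ are familiar from algebraic $K$-theory.

\begin{lem}\label{pairing}
Let $H\subseteq J$ be an open subalgebra, let $\mu$ be the leading position of an element of $H$, and set $L=H\cap J_{\geq\mu}$ and $I=H\cap J_{>\mu}$. Let $\lambda$ be a $(1+H)$-invariant linear character of $1+I$, and put
\[H'=\{a\in H\mid\lambda(W(a,y))=1\text{ for all }y\in L\}.\]
Then $H'$ is an $\lri$-submodule containing $H^2+tH+L$, and one of the following holds.
\begin{enumerate}
\item $H'=H$, and $1+L$ is central in $1+H$ modulo $\ker\lambda$.
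\item $|H:H'|=q$, and $\lambda$ has exactly $q$ extensions to $1+L$. These are permuted transitively by $1+H$, with stabiliser $1+H'$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $HL+LH+tL\subseteq I$. Modulo $\ker\lambda$, the group $1+I$ is central. Hence, for $a\in H$ and $y\in L$, the number
\[\langle a,y\rangle=\lambda\bigl((1+a)(1+y)(1+a)^{-1}(1+y)^{-1}\bigr)\]
is multiplicative in $1+a$, additive in $y$, and depends only on $y+I$.

Put $u=1+a$ and $y'=y(1+y)^{-1}$. The identity $1+uy=u(1+yu)u^{-1}$ reads
\[(1+ay')(1+y)=u(1+y)(1+y'a)u^{-1}.\]
As $1+ay'$ and $1+y'a$ are central modulo $\ker\lambda$, it gives $\langle a,y\rangle=\lambda(W(a,y'))$. The map $y\mapsto y'$ is a bijection of $L$ with $y'\equiv y\bmod I$. Therefore
\[\langle a,y\rangle=\lambda(W(a,y)).\]
In particular, $\langle za,y\rangle=\langle a,zy\rangle$ for $z\in\lri$.

For $b,c\in H$ we have $W(bc,y)=W(b,cy)W(c,yb)$ with $cy,yb\in I$, so $\langle bc,y\rangle=1$. The elements $1+bc$ generate $1+H^2$, because $1+x+bc=(1+x)(1+b'c)$ with $b'=(1+x)^{-1}b\in H$. Thus the pairing is trivial on $H^2$, and consequently additive in $a$.

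It follows that $H'$ is an $\lri$-submodule containing $H^2$, and that $H/H'$ embeds in the Pontryagin dual of $L/I\cong\lri/t\lri$. So $H'\supseteq tH$, and its index is $1$ or $q$. Write $L=I+\lri y_0$. Multiples of $y_0$ commute with each other, whence $L\subseteq H'$. Thus $(1+L)/\ker\lambda$ is abelian, and $\lambda$ has $q$ extensions. The element $1+a$ acts on these by multiplication with $\langle a,\cdot\rangle^{\pm1}$. This gives the two alternatives.
\end{proof}

\subsection{Runs}
Let $\chi$ be an irreducible character of $1+J$. A \emph{run} for $\chi$ is a sequence of \emph{states} $(H_\mu,\lambda_\mu)$, constructed by descending through the positions. Here $H_\mu$ is an open subalgebra. With
\[I_\mu=H_\mu\cap J_{>\mu},\qquad L_\mu=H_\mu\cap J_{\geq\mu},\]
the character $\chi$ is induced from an irreducible representation $\psi_\mu$ of $1+H_\mu$ in which $1+I_\mu$ acts by the scalar character $\lambda_\mu$.

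For large $\mu$, take $H_\mu=J$ and $\lambda_\mu=1$. To pass from $\mu$ to $\mu^-$ we distinguish three cases, which depend only on the state at $\mu$.
\begin{enumerate}
\item[(a)] If $L_\mu=I_\mu$, nothing changes.
\item[(b)] In case (1) of Lemma~\ref{pairing}, the group $1+L_\mu$ acts by scalars in $\psi_\mu$. Let $\lambda_{\mu^-}$ be this scalar character, and keep $H_\mu$ and $\psi_\mu$.
\item[(c)] In case (2), we call $\mu$ a \emph{jump}. Put $H_{\mu^-}=H'$, and choose any extension $\lambda_{\mu^-}$ of $\lambda_\mu$ to $1+L_\mu$. By Clifford's theorem, its isotypic component $\psi_{\mu^-}$ induces $\psi_\mu$.
\end{enumerate}
In each case $I_{\mu^-}=L_\mu$. The final state $(B,\lambda)=(H_0,\lambda_0)$ consists of a subalgebra $B$ and a linear character $\lambda$ of $1+B$ which induces $\chi$. We have
\[I_\mu=B\cap J_{>\mu},\qquad L_\mu=B\cap J_{\geq\mu},\]
and each $\lambda_\mu$ is a restriction of $\lambda$. If there are $e$ jumps, then $\chi(1)=q^e$.

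At a jump $\mu$, exactly one leading position $\nu$ of $H_\mu$ fails to be a leading position of $H_{\mu^-}$. Since $L_\mu\subseteq H_{\mu^-}$, we have $\nu<\mu$. We call $\mu$ and $\nu$ \emph{partners}, and write $\mu^*=\nu$ and $\nu^*=\mu$. The positions lost in this way are exactly those of case (a). We obtain a matching consisting of $e$ disjoint pairs. Positions of case (b) are \emph{unpaired}, and for these we put $\mu^*=0$.

Write $a\perp b$ if $W(za,b)\in\ker\lambda$ for all $z\in\lri$. This relation is symmetric, and
\begin{equation}\label{bal}
ta\perp b\iff a\perp tb.
\end{equation}
The construction gives the following, for all positions $\mu$ and $\sigma$.
\begin{enumerate}
\item[(R1)] $H_\sigma$ contains an element with leading position $\mu$, unless $\mu^*>\max(\mu,\sigma)$.
\item[(R2)] Let $a,b\in H_\sigma$ with $\lp(b)\geq\sigma$. If $a\not\perp b$, then $\sigma$ is a jump, $\lp(b)=\sigma$, and $\lp(a)\leq\sigma^*$. Conversely, if $\sigma$ is a jump, $\lp(b)=\sigma$, and $\lp(a)=\sigma^*$, then $a\not\perp b$.
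\end{enumerate}
For (R2), note that at a jump $H_{\sigma^-}$ contains $H_\sigma\cap J_{>\sigma^*}$, but contains no element with leading position $\sigma^*$.

A position $\mu$ is never the partner of $t^k\mu$. Otherwise (R2) would give $a\not\perp t^ka$ for some $a$, although these elements commute.

\subsection{Multiplication by $t$}

\begin{pps}\label{mono}
In any run, if $\mu$ is a position and $t\mu$ has partner $\beta$, then $\mu^*\geq t\beta$. In particular, $\mu$ is paired.
\end{pps}

\begin{proof}
We first show that
\begin{equation}\label{tH}
tH_{t\sigma}\subseteq H_\sigma\quad\text{for every position }\sigma.
\end{equation}
Let $a\in H_{t\sigma}$, and suppose that $ta\in H_\nu$ for some $\nu>\sigma$. For $y\in L_\nu$ we have $ty\in B\cap J_{>t\sigma}=I_{t\sigma}$. Hence $a\perp ty$, and so $ta\perp y$. Thus $ta\in H_{\nu^-}$, and \eqref{tH} follows by descending induction.

Now put $\sigma=\max(t\mu,\beta)$ and $\sigma'=\max(\mu,t\beta)$. Then $\sigma'\leq t\sigma$ and $\sigma\leq t\sigma'$, so \eqref{tH} gives
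\[tH_{\sigma'}\subseteq H_\sigma,\qquad tH_\sigma\subseteq H_{\sigma'}.\]
Choose $a\in H_\sigma$ with $\lp(a)=\beta$. Whichever of $t\mu$ and $\beta$ is the jump, (R2) shows that, for $b\in H_\sigma$ with $\lp(b)\geq t\mu$,
\begin{equation}\label{star}
a\not\perp b\iff\lp(b)=t\mu.
\end{equation}

Suppose that $\mu^*<t\beta$. By (R1), there is $y\in H_{\sigma'}$ with $\lp(y)=\mu$. By \eqref{star} and \eqref{bal}, we have $ta\not\perp y$. Applying (R2) to $ta,y\in H_{\sigma'}$, we find that $\sigma'$ is a jump whose partner is at least $\min(\mu,t\beta)$.

As $\mu^*<t\beta$, this forces $\sigma'=t\beta$ and $(t\beta)^*>\mu$. Choose $b\in H_{\sigma'}$ with $\lp(b)=(t\beta)^*$. Then $b\not\perp ta$ by (R2), so $tb\not\perp a$. But $tb\in H_\sigma$ and $\lp(tb)>t\mu$, contrary to \eqref{star}.
\end{proof}

\subsection{Forced positions}
Let $\beta=t^{m}e_{ij}$ and $\gamma=t^{m'}e_{jk}$ be positions with $i\neq j\neq k$, and let $\alpha=\lp(\beta\gamma-\gamma\beta)$. Thus $\alpha=t^{m+m'}e_{ik}$ if $i\neq k$, and $\alpha=t^{m+m'}e_{ll}$ with $l=\min(i,j)$ if $i=k$. We say that $(\beta,\gamma)$ \emph{forces} $\alpha$ in a run if
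\[\beta^*<\gamma\quad\text{and}\quad\gamma^*<\beta.\]

\begin{pps}\label{forced}
Suppose that $(\beta,\gamma)$ forces $\alpha$ in two runs, possibly for different characters, which have the same state at $\alpha$. Then they have the same state at $\alpha^-$. Moreover, a position forced in a run is unpaired.
\end{pps}

\begin{proof}
Put $\mu=\min(\beta,\gamma)$ and $\sigma=\max(\beta,\gamma)$, so that $v(\alpha)=v(\mu)+v(\sigma)$. We claim that $K_\nu=H_\nu\cap J_{\geq\mu}$ is the same in both runs for $\sigma\leq\nu\leq\alpha$. This holds for $\nu=\alpha$. For $\sigma<\nu\leq\alpha$,
\[K_{\nu^-}=\{a\in K_\nu\mid a\perp y\text{ for all }y\in K_\nu\cap J_{\geq\nu}\}.\]
Since $\sigma$ is off-diagonal, $v(\nu)>v(\sigma)$. The products $ay$ and $ya$ occurring here therefore lie in $I_\alpha$. So the relation $a\perp y$ is determined by $\lambda_\alpha$, and the claim follows by induction.

By (R1), there are $a,b\in K_\sigma$ with $\lp(a)=\beta$ and $\lp(b)=\gamma$. Since $\sigma^*<\mu$, (R2) gives $a\perp b$ in both runs. Now $ab-ba\in H_\alpha$ has leading position $\alpha$, and
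\[W(za,b)=1+z(ab-ba)(1+zba)^{-1}.\]
As $z$ runs through $\lri$, these elements meet every coset of $1+I_\alpha$ in $1+L_\alpha$. Both characters $\lambda_{\alpha^-}$ are trivial on them, and so they coincide. The algebra $H_{\alpha^-}$ is determined by the state at $\alpha$. This proves the first assertion.

We have also seen that $L_\alpha\neq I_\alpha$, so $\alpha$ is not in case (a). If $\alpha$ were a jump, conjugate the run by an element of $1+H_\alpha$ outside $1+H_{\alpha^-}$. The result is a run with the same matching and the same state at $\alpha$, but a different state at $\alpha^-$. This contradicts the first assertion.
\end{proof}

For each state which leads to a jump, fix once and for all one of the $q$ extensions in case (c). This singles out a \emph{standard run} for each character.

\begin{pps}\label{count}
Let $\mathcal S$ be a set of irreducible characters of $1+J$, all trivial on $1+t^NJ$. Let $\Phi$ be a set of positions. Suppose that each $\alpha\in\Phi$ is forced, by one and the same pair, in the standard runs of all members of $\mathcal S$.

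Let $\mu$ be a position or $0$. Suppose that each of these runs has at most $f$ unpaired positions greater than $\mu$ outside $\Phi\cup t^NJ$. Then these runs have at most $q^f$ distinct states at $\mu$.
\end{pps}

\begin{proof}
In each run, $1+t^NJ\subseteq\ker\lambda$. In particular, positions in $t^NJ$ are unpaired, and the runs all start from the same state.

Among these runs, the state at $\nu$ determines the state at $\nu^-$ if $\nu$ is paired or lies in $t^NJ$. It also does so if $\nu\in\Phi$, by Proposition~\ref{forced}. Otherwise there are at most $q$ possibilities. The states thus form a tree in which every path branches at most $f$ times, each time into at most $q$ branches.
\end{proof}

\section{Unitriangular groups---proof of Theorems~\ref{local} and~\ref{global}}\label{secU}

Let $J$ be the algebra of strictly upper triangular matrices, so that $1+J=\U_n(\lri)$ has commutator subgroup $1+J^2$. We call $(i,h)=e_{i,i+h}$ a \emph{root} of \emph{height} $h$. It is \emph{simple} if $h=1$. Roots are ordered first by $h$ and then by $i$.

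We use the following standard fact.
\begin{enumerate}
\item[(T)] Let $A$ be an open or closed normal subgroup of a profinite group $G$, with $G/A$ abelian. If $A$ acts by the same scalar character in two irreducible representations $\psi$ and $\psi'$, then $\psi'\cong\psi\otimes\eta$ for a linear character $\eta$ of $G/A$.
\end{enumerate}
Indeed, any irreducible constituent $\eta$ of $\psi'\otimes\overline\psi$ will do.

\subsection{A graph on the roots}
Factor each non-simple root in the middle:
\begin{equation}\label{mid}
(i,\ell)=(i,\lfloor\ell/2\rfloor)\cdot(i+\lfloor\ell/2\rfloor,\lceil\ell/2\rceil).
\end{equation}
Let $\Gamma$ be the graph on the roots in which the two factors in \eqref{mid} are joined by an edge. The neighbours of $(i,h)$ are those of
\[(i-h+1,h-1),\qquad(i-h,h),\qquad(i+h,h),\qquad(i+h,h+1)\]
which are roots. A pair of distinct roots $\{\beta,\gamma\}$ \emph{covers} an edge if the edge can be written as $\{\beta,\beta'\}$ with $\beta'\leq\gamma$, or as $\{\gamma,\gamma'\}$ with $\gamma'\leq\beta$.

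\begin{lem}\label{cover}
A pair of distinct roots, $k$ of which are non-simple, covers at most $2+k$ edges of $\Gamma$.
\end{lem}

\begin{proof}
Let the pair be $\beta=(i,h)<\gamma=(j,h')$.

\noindent\textbf{Case 1:} $h'\geq h+2$. No neighbour of $\gamma$ is at most $\beta$. There are at most four edges at $\beta$, and at most three if $h=1$.

\noindent\textbf{Case 2:} $h'=h+1$. There are at most three edges joining $\beta$ to roots of height at most $h$, and at most two if $h=1$. The only other edges which may be covered are $\{\beta,(i+h,h+1)\}$, if $i+h\leq j$, and $\{\gamma,(j-h,h)\}$, if $j-h\leq i$. If both conditions hold, these edges coincide.

\noindent\textbf{Case 3:} $h'=h$. There are at most two edges joining $\beta$ or $\gamma$ to roots of height $h-1$, and none if $h=1$. The edge $\{\beta,(i-h,h)\}$ contributes at most one more. The remaining candidates are $\{\beta,(i+h,h)\}$, if $i+h\leq j$, and $\{\gamma,(j-h,h)\}$, if $j-h\leq i$. Again these coincide if both conditions hold.

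In each case the total is at most $2+k$.
\end{proof}

\subsection{The upper bound in \eqref{bounds}}
Let $\mathcal S$ be a finite set of irreducible characters of degree $q^e$ which lie in distinct twist classes. Choose $N\geq1$ such that they are all trivial on $1+t^NJ$.

Take $w_i=i+\varepsilon i^2$, with $\varepsilon>0$ small and rational, and take $\tau>0$ irrational. Then $v$ induces the above order on the roots. If $\tau$ is small enough, positions of level at most $N$ are ordered first by their root and then by their level. All paired positions have level less than $N$.

Consider the standard run of some $\chi\in\mathcal S$. For distinct roots $\beta$ and $\gamma$, let $M(\beta,\gamma)$ be the number of pairs of the matching with roots $\beta$ and $\gamma$. No pair has two equal roots, so the numbers $M(\beta,\gamma)$, taken over unordered pairs, sum to $e$. Hence there are at most $\binom{e+D-1}{e}$ possibilities for $M$. It suffices to show that at most $q^{2e}$ members of $\mathcal S$ have a given $M$.

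By Proposition~\ref{mono}, the paired positions among $\beta,t\beta,t^2\beta,\dots$ form an initial segment, along which the root of the partner weakly decreases. Let $\alpha=\beta\gamma$ be a factorisation \eqref{mid}, and put
\[a=\sum_{\gamma'>\gamma}M(\beta,\gamma'),\qquad b=\sum_{\beta'>\beta}M(\gamma,\beta'),\qquad\ell_\alpha=a+b+M(\beta,\gamma).\]

We claim that $(t^a\beta,t^{m-a}\gamma)$ forces $t^m\alpha$ whenever $\ell_\alpha\leq m<N$. Since $m-a\geq b+M(\beta,\gamma)$, the partner of $t^{m-a}\gamma$, if any, has root less than $\beta$. The partner of $t^a\beta$, if any, has root at most $\gamma$. If that root is $\gamma$, then its level is less than $b+M(\beta,\gamma)\leq m-a$. This proves the claim.

Let $\Phi$ be the set of the positions $t^m\alpha$ so obtained. Both $\Phi$ and the forcing pairs depend only on $M$.

The number $\ell_\alpha$ counts the pairs of the matching whose roots cover the edge $\{\beta,\gamma\}$. Let $P$ be the number of paired positions with non-simple root. By Lemma~\ref{cover},
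\[\sum_\alpha\ell_\alpha\leq2e+P.\]
So at most $2e+P$ positions with non-simple root lie outside $\Phi\cup t^NJ$. The $P$ paired ones are among them, by Proposition~\ref{forced}. At most $2e$ of them are therefore unpaired.

Let $\mu=e_{13}^-$. Every position greater than $\mu$ and outside $t^NJ$ has a non-simple root. By Proposition~\ref{count}, the members of $\mathcal S$ with the given $M$ have at most $q^{2e}$ states at $\mu$.

Suppose that $\chi$ and $\chi'$ have the same state at $\mu$. The group $(1+H_\mu)/(1+I_\mu)$ embeds in $(1+J)/(1+J_{>\mu})$, which is abelian because $J_{>\mu}\supseteq J^2$. By (T), the representations $\psi_\mu$ and $\psi'_\mu$ differ by a linear character, and this extends to $1+J$. Hence $\chi$ and $\chi'$ lie in the same twist class, so $\chi=\chi'$. This proves the upper bound.

\subsection{The lower bound in \eqref{bounds}}
The group $\U_n(\lri)$ surjects onto the largest class-$2$ quotient $Q$ of $\U_4(\lri)$. The commutator subgroup $Q'\cong\lri^2$ has $(1-q^{-2})q^{2e}$ characters which are trivial on $t^e\lri^2$ but not on $t^{e-1}\lri^2$.

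For each of them, the induced alternating pairing on $Q/Q'\cong\lri^3$ has a radical of index $q^{2e}$. The irreducible characters above it thus have degree $q^e$. Different characters of $Q'$ give different twist classes of $\U_n(\lri)$. This proves the lower bound.

\subsection{Proof of \eqref{first}}
A character $\chi$ of degree $q$ has a run with a single jump. By Lemma~\ref{pairing}, the algebra $B$ contains $J^2+tJ$ and has index $q$. So $1+B$ is normal, and $\chi$ is trivial on its closed commutator subgroup.

We claim that this subgroup contains $1+\mathfrak a$, where $\mathfrak a=J^3+tJ^2$. A position $\alpha=t^me_{ik}$ in $\mathfrak a$ has the two factorisations
\[\alpha=(t^me_{i,k-1})\,e_{k-1,k}=e_{i,i+1}\,(t^me_{i+1,k}).\]
The factors in brackets lie in $J^2+tJ$. At least one of $e_{k-1,k}$ and $e_{i,i+1}$ is the leading position of an element of $B$. We thus obtain commutators $1+y$ in $1+B$ with $y\in\mathfrak a$, $\lp(y)=\alpha$, and arbitrary leading coefficient. The claim follows.

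Modulo $1+\mathfrak a$, the subgroup $1+J^2$ is central and isomorphic to $\F_q^{n-2}$. By (T), twist classes of characters trivial on $1+\mathfrak a$ correspond to vectors $(a_1,\dots,a_{n-2})\in\F_q^{n-2}$. The degree is $q^{\rho/2}$, where $\rho$ is the rank of the alternating matrix with superdiagonal $(a_1,\dots,a_{n-2})$ and no other nonzero entries above the diagonal.

This rank is $2$ exactly when the support of the vector is one index or two consecutive indices. This gives \eqref{first} and completes the proof of Theorem~\ref{local}.

\subsection{Proof of Theorem~\ref{global} and Corollary~\ref{biv}}
By~\cite[Proposition~2.2]{StVo},
\[\zt_{\U_n(\ri)}(s)=\prod_\p\zt_{\U_n(\ri_\p)}(s),\]
the product being over the nonzero primes of $\ri$. Each factor is holomorphic for $\operatorname{Re}(s)>2$. Write $q=|\ri:\p|$ and $x=\operatorname{Re}(s)$. For $x\geq5/2$, Theorem~\ref{local} gives
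\[(1-q^{2-s})^{n-3}\,\zt_{\U_n(\ri_\p)}(s)=1+O(q^{1-x}+q^{4-2x}),\]
with a constant depending only on $n$.

The product $Z(s)$ of these expressions converges absolutely and locally uniformly for $x>5/2$, and $Z(3)>0$. The asymptotic formula follows from Delange's Tauberian theorem~\cite{De}.

For the corollary, we may take $s_1>2$ and $s_2$ real. The group $\U_n(\ri/\p^N)$ has $q^{(n-1)N}$ linear characters. Each twist class of $\U_n(\ri_\p)$ contains at most this many characters of $\U_n(\ri/\p^N)$. Hence \eqref{bounds} yields
\[q^{(n-1)N}\leq\zeta_{\U_n(\ri/\p^N)}(s_1)\leq q^{(n-1)N}(1-2^{2-s_1})^{-D}.\]
The Euler product of $\mathcal Z^{\mathrm{irr}}_{\U_n(\ri)}$ therefore converges if and only if $s_2>n$.

\section{Special linear groups---proof of Theorem~\ref{SL}}\label{secSL}

Let $n\geq3$ and $J=t\Mat_n(\lri)$. Put $G=1+J$, $G_r=G/(1+t^rJ)$, and $\kappa=1+8/n$. We take $\tau=1$ and choose the $w_i$ generic and close to $0$. Positions are then ordered first by their level.

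\subsection{A lemma on preorders}

\begin{lem}\label{pre}
Let $\preceq$ be a reflexive and transitive relation on $\{1,\dots,n\}$ with $k$ equivalence classes. Let $\rho$ be the number of ordered pairs $(i,l)$ with $i\not\preceq l$. Let $g$ be the number of ordered pairs $(i,l)$ with $i\neq l$ and $i\preceq l$ for which no $j\notin\{i,l\}$ satisfies $i\preceq j\preceq l$. Then
\[g+k-1\leq\kappa\rho/2.\]
\end{lem}

\begin{proof}
Let the classes have sizes $n_1,\dots,n_k$, of which $a$ equal $1$ and $b$ equal $2$. A pair counted by $g$ either forms a class of size $2$, or is a cover relation between two singleton classes. A Hasse diagram has no triangles, so Mantel's theorem gives $g\leq\lfloor a^2/4\rfloor+2b$.

Next, $\rho\geq\frac12\sum_cn_c(n-n_c)$. This implies
\[\rho\geq\frac{n(k-1)}2\qquad\text{and}\qquad\rho\geq\frac{a(n-1)}2+b(n-2).\]
The first inequality gives $k-1\leq2\rho/n$. The second gives
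\[\Bigl(\frac12+\frac2n\Bigr)\rho\geq\frac{a(n+4)(n-1)}{4n}+\frac{b(n+4)(n-2)}{2n}.\]
The right-hand side is at least $a^2/4+2b$ if $n\geq4$ or $b=0$. In the remaining case, $n=3$ and $a=b=1$, we have $g=2\leq\rho$. Thus $g\leq(\frac12+\frac2n)\rho$ in all cases, and the lemma follows.
\end{proof}

\subsection{Characters of the congruence subgroup}

\begin{pps}\label{GL}
For $e\geq0$ and $r\geq1$, the group $G_r$ has at most
\[(2e+1)^{n^2}q^{\kappa e+r+n^4}\]
irreducible characters of degree $q^e$, and all its character degrees are powers of $q$.
\end{pps}

\begin{proof}
Consider a run for a character of degree $q^e$. By Proposition~\ref{mono}, there are integers $\delta_{ij}\geq0$ such that $t^me_{ij}$ is paired exactly when $1\leq m\leq\delta_{ij}$. Their sum is $2e$, so there are at most $(2e+1)^{n^2}$ possibilities for $\delta=(\delta_{ij})$.

The same proposition shows that the partner of $t^me_{ij}$ has level at least $\delta_{ij}+1-m$. Sum this inequality over all paired positions. Since taking partners permutes them, both sides sum to $\sum_{i,j}\delta_{ij}(\delta_{ij}+1)/2$. Hence
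\begin{equation}\label{level}
(t^me_{ij})^*\text{ has level exactly }\delta_{ij}+1-m\qquad(1\leq m\leq\delta_{ij}).
\end{equation}

For $m\geq2$, put
\[\Pi_m=\{(i,j)\mid i\neq j,\ \delta_{ij}\leq m-2\}.\]
Suppose that $(i,j),(j,l)\in\Pi_m$. Then $t^{m-1}e_{jl}$ is unpaired. By \eqref{level}, the partner of $te_{ij}$, if any, has level at most $m-2$. So $(te_{ij},t^{m-1}e_{jl})$ forces a position of level $m$. This position is $t^me_{il}$ if $i\neq l$, and is the diagonal position with index $\min(i,j)$ if $i=l$.

Let $\Phi$ be the set of positions forced in this way. Both $\Phi$ and a choice of forcing pairs depend only on $\delta$. Forced positions are unpaired, so $(i,l)\in\Pi_{m+1}$ in the case $i\neq l$.

Call a level $m\geq2$ \emph{stable} if $\Pi_m=\Pi_{m+1}$. The sets $\Pi_m$ increase with $m$, so at most $n^2$ levels, including level $1$, are not stable. Together these contain at most $n^4$ positions.

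At a stable level $m$, the union of $\Pi_m$ and the diagonal is a reflexive and transitive relation. Let $g_m$, $k_m$, and $\rho_m$ be its invariants from Lemma~\ref{pre}. The unpaired off-diagonal positions of level $m$ are indexed by $\Pi_{m+1}=\Pi_m$, and $g_m$ of them lie outside $\Phi$. A diagonal position of level $m$ lies in $\Phi$ unless its index is the largest in its class.

So at most $g_m+k_m\leq\kappa\rho_m/2+1$ unpaired positions of level $m$ lie outside $\Phi$. Moreover, $\rho_m$ is the number of paired off-diagonal positions of level $m$, whence $\sum_m\rho_m\leq2e$.

Altogether, at most $\kappa e+r+n^4$ unpaired positions of level at most $r$ lie outside $\Phi$. Apply Proposition~\ref{count} with $N=r$ and $\mu=0$ to the characters whose standard runs have a given $\delta$. Since the final state determines the character, the result follows.
\end{proof}

\subsection{Passage to $\SL_n$}
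Let $S=G\cap\SL_n(\lri)$, which is open in $\SL_n(\lri)$. Each irreducible character of $\SL_n(\lri)$ lies over an irreducible character of $S$ of no larger degree. At most $|\SL_n(\lri):S|$ of them lie over a given one. It therefore suffices to bound $\alpha(S)$.

Let $S_r$ be the image of $S$ in $G_r$. The determinant identifies $G_r/S_r$ with an abelian group of order $q^r$. Let $\Theta_r(X)$ be the set of irreducible characters of $S$ of degree at most $X$ which factor through $S_r$ but not through $S_{r-1}$. Put
\[T_r=\min\bigl(q^r,\ |(1+t\lri):(1+t\lri)^n|\bigr).\]

Let $\theta\in\Theta_r(X)$, and let $\chi$ be an irreducible character of $G_r$ lying over $\theta$. Let $T$ be the group of linear characters $\eta$ of $G_r/S_r$ with $\chi\eta=\chi$. These are trivial on scalar matrices, so $|T|\leq T_r$.

By Frobenius reciprocity, $\chi|_{S_r}$ has norm $|T|$. It thus has at most $|T|$ irreducible constituents, counted with multiplicity, and $\chi(1)\leq T_rX$. Also, $\chi$ has $q^r/|T|$ distinct twists by characters of $G_r/S_r$, all with the same restriction to $S_r$. Consequently,
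\begin{equation}\label{theta}
|\Theta_r(X)|\leq T_r^2\,q^{-r}\,\bigl|\{\chi\in\operatorname{Irr}(G_r)\mid\chi(1)\leq T_rX\}\bigr|.
\end{equation}

We next bound $r$. Suppose that $r\geq2$, and put $h=\lfloor r/2\rfloor$. The image $A$ of $1+t^{r+1-h}\Mat_n(\lri)$ in $G_r$ is an abelian normal subgroup. The trace form identifies its characters equivariantly with matrices $y\in\Mat_n(\lri/t^h\lri)$.

The kernel of $S_r\to S_{r-1}$ is $\mathfrak{sl}_n(\F_q)$, and $\theta$ is nontrivial on it. So a matrix $y$ lying under $\chi$ is non-scalar modulo $t$. Then $\ad y$ has rank at least $2(n-1)$ modulo $t$, and the $G$-orbit of $y$ has at least $q^{2(n-1)(h-1)}$ elements. By Clifford's theorem,
\[q^{(n-1)(r-3)}\leq\chi(1)\leq q^rX.\]
Hence $\Theta_r(X)$ is empty unless
\begin{equation}\label{rbound}
q^r\leq C\,X^{1/(n-2)}.
\end{equation}
Here and below, $C$ denotes a constant depending only on $n$ and $\lri$.

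For $X\geq2$ and $r$ as in \eqref{rbound}, Proposition~\ref{GL} and \eqref{theta} give
\[|\Theta_r(X)|\leq C\,(\log X)^{n^2+1}\,T_r^{\kappa+2}X^\kappa.\]
Only $O(\log X)$ values of $r$ occur. Since $T_r\leq q^r$, we conclude from \eqref{rbound} that
\[\alpha(S)\leq\kappa+\frac{\kappa+2}{n-2}=1+\frac{11n-8}{n(n-2)}.\]
This expression decreases with $n$, and equals $28/3$ for $n=3$.

If the characteristic of $\lri$ is zero or does not divide $n$, then $(1+t\lri)^n$ is open. In this case $T_r$ is bounded, and $\alpha(S)\leq\kappa$. This proves Theorem~\ref{SL}.

\end{document}
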